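\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\newtheorem{example}[theorem]{\indent\sc Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Ga}{\mathbb{G}_{\rm a}}
\newcommand{\Gm}{\mathbb{G}_{\rm m}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\GrO}{\mathcal{O}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\card}{card}

\title{Effective irrationality measures for binomial functions,\\ uniformly in the exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
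Let $\alpha$ be a positive rational number. We prove that $|\alpha^{1/n}-p/q|\ge q^{-C\log\log q}$ for all $q\ge n\ge3$ and $p/q\ne\alpha^{1/n}$, with an effective constant $C$ that does not depend on $n$. Linear forms in logarithms give the exponent $C\log n$, and Pad\'e approximation gives a result only when $\alpha$ is close to $1$ in terms of $n$. It follows that $|x^n-\alpha y^n|\ge Y^{n-C\log\log Y}$ for all $n$, where $Y=\max(x,y)$. The known uniform bound had $\log Y$ in place of $\log\log Y$. These are special cases of a lower bound for $|\alpha^\omega-\xi|$ with algebraic $\alpha,\omega,\xi$, which we establish at complex and $p$-adic places. The proof uses an interpolation determinant with very unequal orders of derivation.
\end{abstract}

\section{Introduction}

Let $\alpha\neq1$ be a positive rational number. By Roth's theorem, each irrational root $\alpha^{1/n}$ has irrationality exponent $2$. Diophantine equations call for more than this. One needs an inequality
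\begin{equation}\label{eq:measure}
 \Big|\alpha^{1/n}-\frac pq\Big|\ge q^{-\mu}
\end{equation}
in a known range of $q$. When $n$ is itself an unknown, one also needs to control how $\mu$ depends on $n$. The conjecture of Lang and Waldschmidt \cite[Introduction to Chapters X and XI]{Lang} predicts that \eqref{eq:measure} holds for all $q\ge n$ with $\mu$ independent of $n$.

\medskip

The smallest known effective exponents come from Pad\'e approximants to the binomial function, as in the work of A.~Baker \cite{Baker64}, G.~V.~Chudnovsky \cite{Chud83} and M.~A.~Bennett \cite{Bennett}. Our starting point is the article of M.~Kawashima and A.~Po\"els \cite{KP}, who treat $(1-1/\beta)^\omega$ for rational $\omega$, at any place of a number field. The denominators of the approximants contain high powers of the denominator of $\omega$. For $\omega=1/n$, the explicit bound of \cite{KP} therefore requires $|\beta|\gg n$, so it covers only finitely many roots of a given number.

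Results for all $n$ come from other methods. Baker's estimate \cite{Baker73} for linear forms in logarithms gives \eqref{eq:measure} with $\mu=C(\alpha)\log n$. The constant has been much reduced \cite{LMN,Gouillon}, and other routes to effective measures are due to E.~Bombieri \cite{Bombieri} and to F.~Calegari, V.~Dimitrov and Y.~Tang \cite{CDT}. To our knowledge the order $\log n$ has not been lowered; see \cite{Bugeaud} for a survey. The refinement of T.~N.~Shorey \cite{Shorey} can compensate for this factor, but it needs \emph{all} the numbers in the linear form to be close to $1$. In \eqref{eq:measure} this is true of $p/q$ and false of $\alpha$. The recent proofs of the exponent $2$ for $\pi$ and for logarithms of rational numbers \cite{OpenAI,LJZ,Chud26} are ineffective and concern a fixed number.

\medskip

In this article we show that the closeness of $p/q$ alone can be exploited. We obtain \eqref{eq:measure} for all $q\ge n\ge3$ with
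\begin{equation}\label{eq:newmu}
 \mu=C(\alpha)\log\Big(e\,\frac{\log q}{\log n}\Big).
\end{equation}
This is $\GrO(\log\log q)$ whatever $n$ is, and it is bounded as long as $q$ is at most a fixed power of $n$. So the prediction above holds up to a factor $\log\log q$ in the exponent, where a factor $\log q$ was lost before.

We do not obtain the full prediction. Once $\log q$ exceeds a power of $n$, \eqref{eq:newmu} is no better than Baker's bound. In particular, the asymptotic effective irrationality exponent of a single root is not improved.

\medskip

The proof goes as follows. Suppose that $\xi$ is very close to $\alpha^\omega$, with $\omega$ small. We interpolate at the points $(\alpha^k,\xi^k)$, which lie near the curve $X_3=X_2^{\omega}$. For $\omega=1/n$, each derivative along this curve costs a denominator $n$, and this is the origin of the factor $\log n$. We differentiate instead many times in the direction $X_3=\mathrm{constant}$, which is cheap, and only a few times in the direction of $X_3$. The exponent $\omega$ enters only through an additive variable of small degree, which stands for $\log X_3-\omega\log X_2$. The cheap direction makes an angle of size $|\omega|$ with the curve. Because of this, the interpolation matrix is still extremely close to a matrix of small rank. The price is the denominators of the powers of a logarithm, and these account for the factor that remains in \eqref{eq:newmu}.

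Most of the tools are classical. The framework is Baker's method in the form given by P.~Philippon and M.~Waldschmidt \cite{PW}, with the polynomials of N.~I.~Fel'dman and the interpolation determinants of M.~Laurent (see \cite{Wald}). An additive variable carrying the linear form was introduced by N.~Hirata-Kohno \cite{HK}. Its expansion in logarithmic coordinates goes back to Chudnovsky and was developed in \cite{DH}. The idea of giving very different weights to the directions of derivation was suggested by \cite{OpenAI}, where it serves another purpose. What is new here is the choice of directions and orders, together with the rank estimate of Proposition~\ref{prop:upper}.

\medskip

The results are stated in Section~\ref{sec:main}. In Section~\ref{sec:matrix} we construct the matrix and bound its minors from above. In Section~\ref{sec:den} we bound them from below. The main theorem is proved in Section~\ref{sec:proof}, using a zero estimate whose proof is postponed to Section~\ref{sec:zero}. Section~\ref{sec:examples} contains the proofs of the corollaries and some examples, and Section~\ref{sec:padic} treats the $p$-adic case.

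\section{Notation and main result}\label{sec:main}

We write $h$ for the absolute logarithmic Weil height. Let $\K\subset\C$ be a number field of degree at most $d$. Fix $\alpha\in\K^\times$ and a complex number $\lambda$ with $e^\lambda=\alpha$, and put $\alpha^z=e^{\lambda z}$.

Let $\omega\in\K$ with $|\omega|\le1$. We measure how close $\omega$ is to a rational number $u/v$ of our choice; the principal case is $u=0$, $v=1$. So let $u,v$ be integers with $v\ge1$ and $|u|\le v$, and assume that
\[
 \delta:=v\omega-u\quad\text{satisfies}\quad 0<|\delta|\le1 .
\]
Put $E=e/|\delta|$, so that $\log E\ge1$.

\begin{theorem}[Main Theorem]\label{main}
There is an effectively computable constant $C$, depending only on $d$, with the following property. Let $\xi\in\K^\times$ with $\xi\ne\alpha^\omega$, and let $a,w$ be real numbers with
\[
 a\ge\max\{h(\alpha),|\lambda|,1\},\qquad w\ge\max\{h(\xi),|\omega\lambda|,\log E\}.
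\]
Define
\begin{equation}\label{eq:lb}
 \ell=\log\Big(\frac{e\,v\,a\,w}{\log E}\Big),\qquad
 b=\max\Big\{1,\ \frac{h(\omega)}{\max\{\ell,\log E\}}\Big\}.
\end{equation}
Then
\[
 |\alpha^\omega-\xi|\ge\exp(-C\,a\,b\,\ell\,w).
\]
\end{theorem}

\begin{remark}
One always has $b\ell\le\max\{\ell,h(\omega)\}$. With this weaker factor and $v=1$, the bound has the classical shape for two logarithms with an algebraic coefficient \cite{PW}. The gain is that $h(\omega)$ disappears when $\log E$ is comparable to it, although $\alpha$ is not assumed to be close to $1$.
\end{remark}

\begin{corollary}[roots of rational numbers]\label{cor:roots}
There is an effective absolute constant $C$ with the following property. Let $\alpha$ be a positive rational number and put $a=\max\{h(\alpha),1\}$. For all integers $n\ge3$ and $p,q\ge1$ with $p/q\ne\alpha^{1/n}$, we have
\[
 \Big|\alpha^{1/n}-\frac pq\Big|\ge(nq)^{-\mu},\qquad
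 \mu=C\,a\log\Big(e\,a\,\frac{\log(nq)}{\log n}\Big).
\]
\end{corollary}

\begin{corollary}[binomial forms]\label{cor:forms}
Let $\alpha$ be a positive rational number. There is an effective constant $C(\alpha)$ such that, for all positive integers $x,y,n$ with $n\ge3$, $x^n\ne\alpha y^n$ and $Y:=\max\{x,y\}\ge3$, we have
\[
 |x^n-\alpha y^n|\ge Y^{\,n-C(\alpha)\log\log Y}.
\]
\end{corollary}

We shall use Liouville's inequality in the following form \cite[Chapter 3]{Wald}. Let $f\in\Z[X_1,\dots,X_r]$ have length $\mathcal L$ (the sum of the absolute values of its coefficients), and let $\beta_1,\dots,\beta_r\in\K$. Then $\gamma=f(\beta_1,\dots,\beta_r)$ satisfies
\begin{equation}\label{eq:liouville}
 h(\gamma)\le\log\mathcal L+\sum_i(\deg_{X_i}f)\,h(\beta_i),
 \qquad\text{and}\qquad
 \log|\gamma|\ge-d\,h(\gamma)\ \text{ if }\gamma\ne0 .
\end{equation}

\section{Construction of the interpolation matrix}\label{sec:matrix}

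Until the end of Section~\ref{sec:proof} we keep the hypotheses of Theorem~\ref{main}. Let $\kappa\ge36$ be an integer, to be chosen at the end in terms of $d$. The constants implied by $\GrO$ are absolute and effective. Set
\[
 \rho=\xi\alpha^{-\omega},\qquad \varepsilon=|\rho-1|>0 .
\]
We introduce the positive integers
\[
 A=\lceil a\rceil,\quad B=\lceil b\rceil,\quad L=\lceil\ell\rceil,\quad
 R=\lceil(\log E)/L\rceil,\quad W=\lceil w/R\rceil,
\]
and then
\begin{gather*}
 S=\kappa^{12}ABW,\qquad T=RS,\qquad H=LT,\qquad K=\kappa^4L,\\
 D_0=H,\qquad D_1=\kappa^{11}AW,\qquad D_2=\kappa^8BRW,\qquad D_3=\kappa^8AB,\\
 N=D_0D_1D_2D_3 .
\end{gather*}
The $D_i$ will be degrees, $K$ governs the number of points, and $T,S$ govern the long and short orders of derivation.

\begin{lemma}\label{lem:param}
We have $H\le24\kappa^{12}ab\ell w$, and the following properties hold.

\smallskip
$({\rm i})$ Each of $KD_2a$, $KD_3w$, $S\log E$, $T\log(2v)$, $D_1h(\delta)$ and $h(\omega)$ is at most $H$.

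\smallskip
$({\rm ii})$ $1+\log D_1=\GrO(L\log\kappa)$ and $\log N=\GrO(H)$.

\smallskip
$({\rm iii})$ $\kappa D_0\le KT$, \ $\kappa D_1\le S$, \ $\kappa D_2\le T$, \ $\kappa D_3\le S$, \ and $S\le T$.

\smallskip
$({\rm iv})$ $D_1D_2D_3=\kappa^3TS$, \ $N=\kappa^3HTS$ \ and \ $\kappa N=KT^2S$.
\end{lemma}

\begin{proof}
Since $R\le2\log E\le2w$, we have $w\le RW\le3w$. As $H=\kappa^{12}ABLRW$, this gives the bound for $H$, and also $KD_3w\le H$. Moreover $KD_2A=H$, $\log E\le RL$ and $\log(2v)\le L$. By \eqref{eq:lb} we have $h(\omega)\le BRL$. Hence \eqref{eq:liouville} gives $h(\delta)\le h(\omega)+\log(2v)\le2BRL$, and $D_1h(\delta)\le2H/\kappa$. This proves (i).

Next, $W\le w/R+1\le2Lw/\log E$, so $AW\le4L\,aw/\log E\le4Le^{L}$. This gives the first part of (ii). Properties (iii) and (iv) are read off from the definitions, and (iv) implies $N\le H^4$.
\end{proof}

We use Fel'dman's basis for polynomials in one variable. For $i=jL+r$ with $j\ge0$ and $0\le r<L$, put
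\[
 \Delta_i(X)=\binom{X+L}{L}^{j}\binom{X+r}{r}.
\]
This polynomial has degree $i$. For $|z|\le\varrho$, each of its $j+1$ binomial factors has modulus at most $\binom{\varrho+L}{L}\le(\varrho+L)^L/L!$. Hence
\begin{equation}\label{eq:feldman}
 |\Delta_i(z)|\le\big(e(1+\varrho/L)\big)^{i+L}\qquad(|z|\le\varrho).
\end{equation}
For $\mathbf e=(e_0,e_1,e_2,e_3)$ with $0\le e_i<D_i$, let
\[
 P_{\mathbf e}=\Delta_{e_0}(X_0)X_1^{e_1}X_2^{e_2}X_3^{e_3}.
\]
These $N$ polynomials are linearly independent. Given an integer $k$ and $t=(t_0,t_1,t_2)$, define
\begin{align*}
 y(t)&=\log(1+t_2)-\delta\log(1+t_1),\\
 \Phi_k(t)&=\big(k+t_0,\ y(t),\ \alpha^k(1+t_1)^v,\ \xi^k(1+t_1)^u(1+t_2)\big).
\end{align*}
Let $\cM$ be the matrix whose columns are indexed by $\mathbf e$ and whose rows are indexed by the pairs $(k,\mathbf s)$ with
\begin{equation}\label{eq:rows}
 0\le k\le4K,\qquad 0\le s_0,s_1\le4T,\qquad 0\le s_2\le4S .
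\end{equation}
Its entry is $[t^{\mathbf s}]P_{\mathbf e}(\Phi_k(t))$, the coefficient of $t_0^{s_0}t_1^{s_1}t_2^{s_2}$.

\begin{proposition}\label{prop:upper}
Suppose that $\varepsilon\le e^{-\kappa H}$. Then every $N\times N$ minor $\Theta$ of $\cM$ satisfies
\[
 |\Theta|\le\exp\Big(-\tfrac12\kappa NH+\GrO(NH\log\kappa)\Big).
\]
\end{proposition}

\begin{proof}
Let $\cM^*$ be the matrix obtained from $\cM$ on replacing $\xi$ by $\alpha^\omega$. Consider the entire functions
\[
 F_{\mathbf e}(z_0,z_1,z_2)
 =P_{\mathbf e}\big(z_0,\ z_2,\ e^{\lambda z_0+z_1},\ e^{\omega(\lambda z_0+z_1)+z_2}\big)
 =\sum_{\mathbf n}f_{\mathbf n}(\mathbf e)\,z_0^{n_0}z_1^{n_1}z_2^{n_2},
\]
and put
\[
 Z_0=k+t_0,\qquad Z_1=v\log(1+t_1)-\lambda t_0,\qquad Z_2=y(t).
\]
We have $\lambda Z_0+Z_1=k\lambda+v\log(1+t_1)$ and $v\omega-\delta=u$. Therefore the entry of $\cM^*$ is
\begin{equation}\label{eq:expansion}
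 [t^{\mathbf s}]F_{\mathbf e}(Z_0,Z_1,Z_2)=\sum_{\mathbf n}c_{\mathbf n}(k,\mathbf s)f_{\mathbf n}(\mathbf e),
 \qquad c_{\mathbf n}(k,\mathbf s)=[t^{\mathbf s}]Z_0^{n_0}Z_1^{n_1}Z_2^{n_2}.
\end{equation}

We estimate the terms of this series. On the polydisc
\[
 |z_0|\le10eK,\qquad |z_1|\le2(1+|\lambda|),\qquad |z_2|\le8,
\]
inequality \eqref{eq:feldman}, the bounds $|\omega|\le1$, $|\lambda|\le a$, $|\omega\lambda|\le w$, and Lemma~\ref{lem:param} give
\[
 \log|F_{\mathbf e}|\le\GrO\big(D_0\log\kappa+D_1+KD_2a+KD_3w\big)=\GrO(H\log\kappa).
\]
On the polydisc $|t_0|\le1$, $|t_1|\le1/(2v)$, $|t_2|\le1/(2E)$, we have
\[
 |Z_0|\le5K,\qquad |Z_1|\le1+|\lambda|,\qquad |Z_2|\le1/E+|\delta|\le4/E .
\]
Extracting the coefficient of $t^{\mathbf s}$ on this polydisc costs a factor at most $(2v)^{4T}(2E)^{4S}=e^{\GrO(H)}$. Cauchy's inequalities on the two polydiscs thus yield
\begin{equation}\label{eq:terms}
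 |c_{\mathbf n}(k,\mathbf s)f_{\mathbf n}(\mathbf e)|\le e^{\GrO(H\log\kappa)}\,2^{-n_0-n_1-n_2}\,e^{-n_0}E^{-n_2}.
\end{equation}

The series $Z_1$ and $Z_2$ have no constant term. The first involves only $t_0,t_1$ and the second only $t_1,t_2$. Hence $c_{\mathbf n}(k,\mathbf s)=0$ unless
\begin{equation}\label{eq:support}
 n_1\le8T\qquad\text{and}\qquad n_2\le4T+4S .
\end{equation}
Let $\mathcal N$ be the set of $\mathbf n$ with $n_0<\kappa H$, $n_1\le8T$ and $n_2<2\kappa S$. By Lemma~\ref{lem:param} (iv),
\[
 \card\mathcal N\le18\kappa^2HTS\le N/2 .
\]
We claim that
\begin{equation}\label{eq:weight}
 n_0+n_2\log E\ge\kappa H\qquad\text{for every $\mathbf n\notin\mathcal N$ satisfying \eqref{eq:support}.}
\end{equation}
This is clear if $n_0\ge\kappa H$. Otherwise $2\kappa S\le n_2\le4(R+1)S$, which forces $R\ge2$. Then $\log E>(R-1)L\ge RL/2$, and so $n_2\log E\ge\kappa SRL=\kappa H$. The claim follows.

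Let $\cM_1$ be the matrix obtained by keeping in \eqref{eq:expansion} only the terms with $\mathbf n\in\mathcal N$. It is a sum of $\card\mathcal N$ matrices of rank at most one, so its rank is at most $N/2$. By \eqref{eq:terms}, the entries of $\cM_1$ and $\cM^*$ are at most $e^{\GrO(H\log\kappa)}$ in modulus. By \eqref{eq:terms} and \eqref{eq:weight}, those of $\cM^*-\cM_1$ are at most $e^{-\kappa H+\GrO(H\log\kappa)}$.

An entry of $\cM$ is the corresponding entry of $\cM^*$ multiplied by $\rho^{ke_3}$. Since $ke_3\le4H$, we have $|\rho^{ke_3}-1|\le e^{\GrO(H)}\varepsilon$. Thus $\cM=\cM_1+\cM_2$, where the entries of $\cM_2$ are at most $e^{-\kappa H+\GrO(H\log\kappa)}$.

Expand $\Theta$ by multilinearity in the columns. Among the $2^N$ resulting determinants, those with more than $N/2$ columns from $\cM_1$ vanish. Each of the others has modulus at most $N!\exp(-\kappa NH/2+\GrO(NH\log\kappa))$. Since $\log N=\GrO(H)$, the proposition follows.
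\end{proof}

\section{Denominators and related estimates}\label{sec:den}

We now bound the non-zero minors of $\cM$ from below. Write $\Lambda_m=\mathrm{lcm}(1,\dots,m)$ and $\Lambda_0=1$. We use the Chebyshev bound $\log\Lambda_m\le2m$.

\begin{lemma}\label{lem:den}
$({\rm i})$ For all integers $i,s\ge0$ and $k$, we have $\Lambda_L^{\,s}\,[t^s]\Delta_i(k+t)\in\Z$.

\smallskip
$({\rm ii})$ Put $\Omega=\prod_{i=1}^{D_1}\Lambda_{\lfloor4T/i\rfloor}$. Then $\Omega\,[t^s]\log^j(1+t)\in\Z$ for $0\le j\le D_1$ and $0\le s\le4T$. Moreover $\log\Omega=\GrO(H\log\kappa)$.
\end{lemma}

\begin{proof}
(i) For $r\le L$, Vandermonde's identity expresses $\binom{k+z+r}{r}$ as an integer linear combination of $1$ and the polynomials
\[
 \binom zj=\frac zj\prod_{m=1}^{j-1}\Big(\frac zm-1\Big)\qquad(1\le j\le r).
\]
These lie in $\Z[t]$ when $z=\Lambda_Lt$. Hence $\Delta_i(k+\Lambda_Lt)\in\Z[t]$.

(ii) The coefficient is a sum of terms $\pm1/(m_1\cdots m_j)$ with positive integers $m_i$ whose sum is $s$. Arrange them in decreasing order. Then $m_i\le4T/i$, so the product divides $\Omega$. Finally $\log\Omega\le8T(1+\log D_1)$, and Lemma~\ref{lem:param} (ii) applies.
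\end{proof}

Part (ii) is the reason why the factor $w/\log E$ appears in the definition of $\ell$.

\begin{proposition}\label{prop:lower}
Every non-zero $N\times N$ minor $\Theta$ of $\cM$ satisfies
\[
 |\Theta|\ge\exp\big(-\GrO(dNH\log\kappa)\big).
\]
\end{proposition}

\begin{proof}
Regard $\alpha,\xi,\delta$ as indeterminates. An entry of $\cM$ is
\[
 \alpha^{ke_2}\xi^{ke_3}\,[t^{\mathbf s}]\,\Delta_{e_0}(k+t_0)\,
 \big(\log(1+t_2)-\delta\log(1+t_1)\big)^{e_1}(1+t_1)^{ve_2+ue_3}(1+t_2)^{e_3}.
\]
It is a polynomial in $\alpha,\xi,\delta$ of partial degrees at most $4KD_2$, $4KD_3$, $D_1$. By Lemma~\ref{lem:den}, its coefficients become integers after multiplication by $Q=\Lambda_L^{4T}\Omega^2$, and $\log Q=\GrO(H\log\kappa)$.

Apply Cauchy's inequality with $|t_0|=1$, $|t_1|=1/(2v)$, $|t_2|=1/2$ and $|\delta|=1$. By \eqref{eq:feldman} and $|ve_2+ue_3|\le v(D_2+D_3)$, each of these coefficients has modulus at most
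\[
 \big(e(1+5K/L)\big)^{D_0+L}\,2^{D_1}\,e^{D_2+D_3}\,2^{D_3}\,(2v)^{4T}2^{4S}=e^{\GrO(H\log\kappa)}.
\]
So $Q^N\Theta$ is the value at $(\alpha,\xi,\delta)$ of an integer polynomial of length $e^{\GrO(NH\log\kappa)}$ and partial degrees at most $4NKD_2$, $4NKD_3$, $ND_1$. By \eqref{eq:liouville} and Lemma~\ref{lem:param} (i), its height is $\GrO(NH\log\kappa)$. The same then holds for $h(\Theta)$, and we conclude by the second part of \eqref{eq:liouville}.
\end{proof}

Two degenerate situations are handled directly.

\begin{lemma}\label{lem:degenerate}
There is an effective constant $c(d)$ such that $\varepsilon\ge e^{-c(d)H}$ in each of the following cases.

\smallskip
$({\rm i})$ $m+m'\omega=0$ for some integers $m,m'$ with $|m|\le D_2$ and $0<|m'|\le D_3$.

\smallskip
$({\rm ii})$ Both $\alpha$ and $\xi$ are roots of unity.
\end{lemma}

\begin{proof}
We may assume $\varepsilon\le1$. Let $r$ be a positive integer. If $\rho^r=1$, then $\varepsilon\ge1/r$ because $\rho\neq1$. In any case $|\rho^r-1|\le r2^r\varepsilon$.

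(i) We may assume $m'>0$ and take $r=m'\le H$. The number $\rho^r=\xi^{m'}\alpha^m$ lies in $\K$ and has height at most $D_3w+D_2a\le2H$. If it differs from $1$, then \eqref{eq:liouville} gives $|\rho^r-1|\ge e^{-3dH}$.

(ii) Take for $r$ the number of roots of unity in $\K$, so that $r\le2d^2$. Then $r\lambda=2\pi ij$ for an integer $j$ with $|j|\le ra$, and $\rho^r=e^{-2\pi ij\omega}$. Suppose $\rho^r\ne1$. Let $j'$ be an integer nearest to the real part of $j\omega$, and put $z=j'-j\omega$. Then $z\ne0$, $|j'|\le|j|$ and $h(z)\le h(\omega)+\log(2ra)$. Since $|\mathrm{Re}\,z|\le1/2$, we have $|e^{2\pi iz}-1|\ge c\min\{1,|z|\}$ with an absolute constant $c>0$. It remains to apply \eqref{eq:liouville} to $z$, and to recall that $h(\omega)\le H$ and $a\le H$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proposition}\label{prop:rank}
If neither case of Lemma~$\ref{lem:degenerate}$ occurs, then $\cM$ has rank $N$.
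\end{proposition}

\begin{proof}
Let $G=\Ga^2\times\Gm^2$, with coordinates $X_0,X_1,X_2,X_3$. Consider the points $g_k=(k,0,\alpha^k,\xi^k)$, which are the multiples of $g_1$, and the invariant derivations
\[
 \partial_0=\frac{\partial}{\partial X_0},\qquad
 \partial_1=-\delta\frac{\partial}{\partial X_1}+vX_2\frac{\partial}{\partial X_2}+uX_3\frac{\partial}{\partial X_3},\qquad
 \partial_2=\frac{\partial}{\partial X_1}+X_3\frac{\partial}{\partial X_3}.
\]
Suppose that the rank is less than $N$. Then there is a non-zero polynomial $P$, with $\deg_{X_i}P<D_i$, such that $P(\Phi_k(t))$ lies in the ideal $(t_0^{4T+1},t_1^{4T+1},t_2^{4S+1})$ for $0\le k\le4K$. The substitutions $t_1\mapsto e^{t_1}-1$ and $t_2\mapsto e^{t_2}-1$ preserve this ideal. Hence $(\partial_0^{s_0}\partial_1^{s_1}\partial_2^{s_2}P)(g_k)=0$ in the range \eqref{eq:rows}.

We apply Theorem~\ref{thm:zero} below with $\Sigma=\{g_0,\dots,g_K\}$ and $(T_0,T_1,T_2)=(T,T,S)$. It provides a connected algebraic subgroup $G'\ne G$ such that
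\begin{equation}\label{eq:obstruction}
 \nu\cdot\card(G_I\cap G')\cdot\prod_{j\in J}T_j\le24\prod_{i\in I}D_i,
 \qquad \nu=\card\big((\Sigma+G')/G'\big).
\end{equation}
Here $G_I$ is any coordinate subgroup whose Lie algebra is a complement of $\Lie G'$, and $(\partial_j)_{j\in J}$ is any subfamily that is linearly independent modulo $\Lie G'$.

We have $G'=G'_{\rm a}\times G'_{\rm m}$, with a vector subspace $G'_{\rm a}$ and a subtorus $G'_{\rm m}$. When $G'_{\rm m}$ has dimension one, it is the kernel of a character $\chi=X_2^mX_3^{m'}$ with $m,m'$ coprime. On $(\partial_0,\partial_1,\partial_2)$, the forms $dX_1$ and $d\chi/\chi$ take the values
\[
 (0,\,-\delta,\,1)\qquad\text{and}\qquad(0,\ vm+um',\ m').
\]
The determinant formed from the last two entries of these vectors is $-v(m+m'\omega)$.

\medskip

\textbf{Case I: $G'_{\rm a}$ contains the $X_0$-axis.} Then $G'_{\rm a}$ is $\Ga^2$ or the line $X_1=0$. The table lists all the possibilities, with an admissible choice of $I,J$ and the resulting consequence of \eqref{eq:obstruction}.
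\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{|c|c|l|c|c|l|}
\hline
 & G'_{\rm a} & G'_{\rm m} & I & J & \text{consequence}\\ \hline
1 & \Ga^2 & \ker\chi,\ m'=0 & \{2\} & \{1\} & T\le24D_2\\
2 & \Ga^2 & \ker\chi,\ m'\ne0 & \{3\} & \{2\} & S\le24D_3\\
3 & \Ga^2 & \{1\} & \{2,3\} & \{1,2\} & TS\le24D_2D_3\\ \hline
4 & X_1=0 & \Gm^2 & \{1\} & \{1\} & T\le24D_1\\
5 & X_1=0 & \ker\chi,\ m+m'\omega\ne0 & \{1,2\}\text{ or }\{1,3\} & \{1,2\} & TS\le24D_1\max\{D_2,D_3\}\\
6 & X_1=0 & \ker\chi,\ m+m'\omega=0 & \{1,2\}\text{ or }\{1,3\} & \{1\} & T\le24D_1\\
7 & X_1=0 & \{1\} & \{1,2,3\} & \{1,2\} & \nu\,TS\le24D_1D_2D_3\\ \hline
\end{array}
\]
Line 6 needs an explanation. There $m'\ne0$, and since case (i) of Lemma~\ref{lem:degenerate} is excluded, we have $|m|>D_2$ or $|m'|>D_3$. In the first event take $I=\{1,2\}$, for which $\card(G_I\cap G')=|m|$. In the second take $I=\{1,3\}$, for which $\card(G_I\cap G')=|m'|$. Either way \eqref{eq:obstruction} gives $T\le24D_1$.

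As $\kappa>24$, lines 1 to 6 contradict Lemma~\ref{lem:param} (iii). By Lemma~\ref{lem:param} (iv), line 7 gives $\nu\le24\kappa^3<K$. Then two of the pairs $(\alpha^k,\xi^k)$ coincide, so $\alpha$ and $\xi$ are roots of unity. This is excluded as well.

\medskip

\textbf{Case II: $G'_{\rm a}$ does not contain the $X_0$-axis.} Then the $g_k$ are distinct modulo $G'$, so $\nu=K+1$. Let $G''$ be the sum of $G'$ and the $X_0$-axis.

If $G''=G$, we take $I=J=\{0\}$ and get $KT\le24D_0$, against Lemma~\ref{lem:param} (iii). Otherwise $G''$ occurs in the table. Adjoining the index $0$ to the sets $I$ and $J$ chosen for $G''$ gives admissible sets for $G'$, with the same intersection number. This multiplies the left side of \eqref{eq:obstruction} by $T$ and its right side by $D_0$. In lines 1 to 6 we used only $\nu\ge1$, and now $\nu T\ge D_0$. So we reach the same contradictions. In line 7 we get $KT^2S\le24N$, against Lemma~\ref{lem:param} (iv).
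\end{proof}

\begin{proof}[Proof of Theorem $\ref{main}$]
Take $\kappa>c(d)$ and suppose that $\varepsilon\le e^{-\kappa H}$. Then neither case of Lemma~\ref{lem:degenerate} occurs. By Proposition~\ref{prop:rank}, the matrix $\cM$ has a non-zero $N\times N$ minor. Comparing Propositions~\ref{prop:upper} and~\ref{prop:lower}, we find
\[
 \kappa=\GrO(d\log\kappa).
\]
This is false once $\kappa$ exceeds an effective bound depending only on $d$. For such a $\kappa$ we therefore have $\varepsilon>e^{-\kappa H}$. Since $|\alpha^\omega|\ge e^{-w}$, Lemma~\ref{lem:param} gives
\[
 |\alpha^\omega-\xi|\ge e^{-w-\kappa H}\ge\exp(-25\kappa^{13}ab\ell w).\qedhere
\]
\end{proof}

\section{A zero estimate with unequal multiplicities}\label{sec:zero}

This section is independent of the others. Its result belongs to the family of Philippon's zero estimates \cite{Phil86,Phil96}, and the first half of the proof follows D.~Roy's account in \cite[Chapters 5 and 8]{Wald}. We include a proof of the precise form that we use.

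Let $G$ be a product of $r$ complex groups, each equal to $\Ga$ or $\Gm$, with coordinates $X_1,\dots,X_r$. We write its law additively and identify $\Lie G$ with the space of invariant derivations. For $I\subset\{1,\dots,r\}$, let $G_I$ be the product of the factors with index in $I$. For a finite set $\Sigma\subset G$ containing $0$, let $\Sigma(n)$ be the set of sums of $n$ elements of $\Sigma$, with $\Sigma(0)=\{0\}$. Multi-indices are compared coordinatewise.

\begin{theorem}\label{thm:zero}
Let $(\partial_j)$ be a finite family in $\Lie G$ and $\mathbf T=(T_j)$ a family of non-negative integers. Let $D_1,\dots,D_r$ be positive integers, and let $P$ be a non-zero polynomial with $\deg_{X_i}P\le D_i$. Suppose that $\partial^\sigma P$ vanishes on $\Sigma(r)$ for all $\sigma\le r\mathbf T$. Then there is a connected algebraic subgroup $G'\ne G$ such that
\[
 \card\big((\Sigma+G')/G'\big)\cdot\card(G_I\cap G')\cdot\prod_{j\in J}(T_j+1)\le r!\prod_{i\in I}D_i
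\]
whenever $\Lie G=\Lie G_I\oplus\Lie G'$ and the $\partial_j$ with $j\in J$ are linearly independent modulo $\Lie G'$.
\end{theorem}

\begin{proof}
\textbf{Step 1.} Translations and invariant derivations preserve the bounds $\deg_{X_i}\le D_i$. For $0\le n\le r$, put
\[
 Z_n=\{g\in G\,;\ (\partial^\sigma P)(g+s)=0\text{ for all }s\in\Sigma(n)\text{ and }\sigma\le n\mathbf T\}.
\]
We have $Z_0\supset\dots\supset Z_r\ni0$ and $\dim Z_0\le r-1$. So there is an $n<r$ with $\dim Z_n=\dim Z_{n+1}$. Let $V$ be an irreducible component of $Z_{n+1}$ of this dimension, and let $G'$ be the identity component of its stabilizer. Then $\dim G'\le\dim V<r$.

Let $\mathcal P$ be the vector space spanned by the polynomials
\[
 g\longmapsto(\partial^\sigma P)(g+s+z)\qquad(s\in\Sigma(n),\ \sigma\le n\mathbf T,\ z\in V).
\]
Its common zeros form the set $Z=\{g\in G\,;\ g+V\subset Z_n\}$. For $g\in Z$, the translate $g+V$ is one of the finitely many components of $Z_n$ of maximal dimension. Hence $Z$ is a finite union of cosets of $G'$. Moreover $G'+V=V\subset Z_{n+1}$, and therefore
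\begin{equation}\label{eq:vanish}
 \partial^\tau Q\ \text{ vanishes on }\Sigma+G'\qquad(Q\in\mathcal P,\ \tau\le\mathbf T).
\end{equation}

\medskip

\textbf{Step 2.} Fix $I$ and $J$ as in the statement. The sum map $G_I\times G'\to G$ is surjective with finite kernel, so each coset of $G'$ meets $G_I$ in exactly $\card(G_I\cap G')$ points. In particular $Z\cap G_I$ is finite, and the set $Z'=(\Sigma+G')\cap G_I$ has
\[
 \card\big((\Sigma+G')/G'\big)\cdot\card(G_I\cap G')
\]
elements.

For $j\in J$, write $\partial_j=\partial_j'+\partial_j''$ with $\partial_j'\in\Lie G_I$ and $\partial_j''\in\Lie G'$. All these derivations commute, and the $\partial''_j$ preserve vanishing on a coset of $G'$. So \eqref{eq:vanish} remains true with $\partial'$ in place of $\partial$, for $\tau$ supported on $J$.

The $\partial_j'$ are linearly independent. Complete them to a basis of $\Lie G_I$, and use the corresponding exponential coordinates $x_j$ on $G_I$ at a point of $Z'$. The restriction of each $Q\in\mathcal P$ then lies in the ideal generated by the $x_j^{T_j+1}$, $j\in J$, and by the remaining coordinates. This ideal has colength $\prod_{j\in J}(T_j+1)$.

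\medskip

\textbf{Step 3.} Let $c=\card I$. Since $Z\cap G_I$ is finite, we can choose $Q_1,\dots,Q_c\in\mathcal P$ successively, so that each $Q_i$ vanishes identically on no positive-dimensional component of the zero set in $G_I$ of the preceding ones. These $c$ polynomials have finitely many common zeros in $G_I$. By Step 2, each point of $Z'$ is such a zero, with multiplicity at least $\prod_{j\in J}(T_j+1)$. By B\'ezout's theorem on $(\mathbb P^1)^c$, the multiplicities of the isolated common zeros add up to at most $c!\prod_{i\in I}D_i$. The theorem follows.
\end{proof}

\section{Consequences and examples}\label{sec:examples}

\begin{proof}[Proof of Corollary $\ref{cor:roots}$]
We may assume $|\alpha^{1/n}-p/q|\le1$. Write $\alpha=s/t$ in lowest terms.

Suppose first that $n\le a$. We have $|tp^n-sq^n|\ge1$ and $t(1+\alpha^{1/n})^n\le2^ne^a$. The mean value theorem then gives
\[
 |\alpha^{1/n}-p/q|\ge n^{-1}e^{-a}(2q)^{-n}\ge(nq)^{-3a}.
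\]

Suppose now that $n>a$. We apply Theorem~\ref{main} with the real logarithm $\lambda$ and with $\omega=1/n$, $u=0$, $v=1$, $\xi=p/q$. Then $\log E=1+\log n>h(\omega)$, so $b=1$. Since $|\omega\lambda|\le1$ and $h(\xi)\le\log(4q)$, we may take $w=3\log(nq)$. This gives $\ell\le3\log\big(ea\log(nq)/\log n\big)$, and the result follows.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{cor:forms}$]
Here $c_1,c_2,c_3$ denote positive effective constants depending only on $\alpha$. If $x=y$, or if $(x/y)^n$ lies outside $[\alpha/2,2\alpha]$, then $|x^n-\alpha y^n|\ge c_1Y^n$, which suffices. Otherwise
\[
 n/Y\le n|\log(x/y)|\le|\log\alpha|+\log2,
\]
so that $n\le c_2Y$. Moreover
\[
 |x^n-\alpha y^n|\ge|x-\alpha^{1/n}y|\cdot\max\{x,\alpha^{1/n}y\}^{n-1}\ge c_3Y^{n-1}\,|\alpha^{1/n}-x/y| .
\]
Since $ny\le c_2Y^2$, Corollary~\ref{cor:roots} completes the proof.
\end{proof}

The table gives the order of magnitude of the exponent $\mu$ in \eqref{eq:measure} for fixed $\alpha$, as $n$ tends to infinity. The number $c>1$ is fixed.
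\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{|c||c|c|}
\hline
\text{size of }q & \text{Corollary \ref{cor:roots}} & \text{Baker \cite{Baker73}}\\ \hline
n^c & 1 & \log n\\ \hline
\exp\big((\log n)^c\big) & \log\log n & \log n\\ \hline
\exp\exp\sqrt{\log n} & \sqrt{\log n} & \log n\\ \hline
\exp(n^{1/c}) & \log n & \log n\\ \hline
\end{array}
\]

\begin{example}[irrational exponents]
Fix non-zero algebraic numbers $\alpha,\beta$ and a logarithm of $\alpha$. Take $\omega=\beta/n$ with $n\ge\max\{3,|\beta|\}$, and $u=0$, $v=1$. Both $h(\omega)$ and $\log E$ differ from $\log n$ by a bounded amount, so $b$ is bounded. Theorem~\ref{main} gives, for every rational $p/q\ne\alpha^{\beta/n}$,
\[
 \Big|\alpha^{\beta/n}-\frac pq\Big|\ge(nq)^{-C\log\left(e\log(nq)/\log n\right)},
\]
with $C$ independent of $n$, $p$ and $q$. For $q\ge n$ the right side is at least $q^{-C'\log\log q}$. So the whole sequence $(\alpha^{\beta/n})_n$ satisfies, with one constant, a measure of the shape known for a single Gel'fond--Schneider number.
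\end{example}

\begin{example}[division of the circle]
Take $\K=\Q(i)$, $\alpha=1$, $\lambda=2\pi i$, $\omega=1/n$ and $\xi=(q+ip)/(q-ip)$. The map $t\mapsto(1+it)/(1-it)$ is injective and $2$-Lipschitz on the real line, and it sends $\tan(\pi/n)$ to $e^{2\pi i/n}$. For $n\ge5$ this root of unity is not in $\K$. Hence, with an absolute constant $C$,
\[
 \Big|\tan\frac\pi n-\frac pq\Big|\ge(nq)^{-C\log\left(e\log(nq)/\log n\right)}\qquad(n\ge5,\ q\ge1).
\]
\end{example}

\section{The $p$-adic binomial case}\label{sec:padic}

Let $p$ be a prime number and $\K\subset\C_p$ a number field of degree at most $d$, with $|p|_p=1/p$. Put $r_p=p^{-1/(p-1)}$. Let $\alpha,\omega\in\K$ satisfy $|\alpha-1|_p<r_p$ and $|\omega|_p\le1$. Set $\lambda=\log_p\alpha$ and $\alpha^\omega=\exp_p(\omega\lambda)$. Let $u,v$ be integers with $v\ge1$, $|u|\le v$ and $\delta:=v\omega-u\ne0$, and put $E=e/|\delta|_p$.

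\begin{theorem}\label{thm:padic}
Let $\xi\in\K^\times$ with $\xi\ne\alpha^\omega$. Let $a\ge\max\{h(\alpha),1\}$ and $w\ge\max\{h(\xi),\log E\}$, and define $\ell,b$ by \eqref{eq:lb}. Then
\[
 |\alpha^\omega-\xi|_p\ge\exp(-C\,a\,b\,\ell\,w),
\]
where $C$ is effective and depends only on $d$ and $p$.
\end{theorem}

\begin{proof}
We use the same parameters and the same matrix $\cM$, with $\varepsilon=|\rho-1|_p=|\alpha^\omega-\xi|_p$. Implied constants may now depend on $d$ and $p$. Inequality \eqref{eq:liouville} holds for $|\cdot|_p$. Lemmas~\ref{lem:param} and~\ref{lem:den} and Propositions~\ref{prop:lower} and~\ref{prop:rank} involve only heights and algebra, so they remain valid. Two points have to be checked.

\medskip

\textbf{The degenerate cases.} A root of unity other than $1$ is at distance at least $r_p$ from $1$. Also $|\rho^r-1|_p\le\varepsilon$ for all $r\ge1$ when $\varepsilon\le1$. With these two facts, case (i) of Lemma~\ref{lem:degenerate} is treated as before. In case (ii) we have $\alpha=1$ and $\rho=\xi$, so $\varepsilon\ge r_p$.

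\medskip

\textbf{The upper bound.} We have $|\lambda|_p=|\alpha-1|_p<r_p$, and the ramification index of $\K$ is at most $d$. Hence $\varrho=p^{1/(2d(p-1))}$ satisfies $\varrho|\lambda|_p<r_p$ and $1<\varrho<e$. On the polydisc
\[
 |z_0|_p\le\varrho,\qquad |z_1|_p\le p^{-2},\qquad |z_2|_p\le p^{-2},
\]
the exponentials in $F_{\mathbf e}$ converge and have absolute value $1$. Since $|1/j!|_p\le p^j$, we get $|F_{\mathbf e}|_p\le(p\varrho)^{D_0}$ there. On the polydisc $|t_0|_p,|t_1|_p\le p^{-2}$, $|t_2|_p\le p^{-2}|\delta|_p$, we have
\[
 |Z_0|_p\le1,\qquad |Z_1|_p\le p^{-2},\qquad |Z_2|_p\le p^{-2}|\delta|_p .
\]
Cauchy's inequalities, \eqref{eq:support} and $S\log E\le H$ now give
\[
 |c_{\mathbf n}(k,\mathbf s)f_{\mathbf n}(\mathbf e)|_p\le e^{\GrO(H)}\varrho^{-n_0}E^{-n_2}
 \le e^{\GrO(H)}\varrho^{-(n_0+n_2\log E)} .
\]
Suppose $\varepsilon\le e^{-\kappa H}$. By \eqref{eq:weight}, we again have $\cM=\cM_1+\cM_2$, where $\cM_1$ has rank at most $N/2$ and entries bounded by $e^{\GrO(H)}$, while $\cM_2$ has entries bounded by $e^{\GrO(H)}\varrho^{-\kappa H}$. So every $N\times N$ minor satisfies $|\Theta|_p\le e^{\GrO(NH)}\varrho^{-\kappa NH/2}$.

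\medskip

As in Section~\ref{sec:proof}, this leads to $\kappa\log\varrho=\GrO(\log\kappa)$, which is false when $\kappa$ is large in terms of $d$ and $p$. Hence $\varepsilon>e^{-\kappa H}$, and the theorem follows from Lemma~\ref{lem:param}.
\end{proof}

\begin{example}
Take $p=2$, $\alpha=5$, $\omega=2^t$, $u=0$ and $v=1$. Let $k\ge t\ge1$, and let $x\ne5^{2^t}$ be an integer with $0<|x|\le2^k$. By Theorem~\ref{thm:padic}, the $2$-adic valuation of $5^{2^t}-x$ is at most $Ck\log(ek/t)$, with an absolute constant $C$. The usual estimates for $p$-adic logarithms give $Ckt$.
\end{example}

\end{document}
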